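# Simplicial volume detects the Euler characteristic of nonpositively curved cubical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether a closed aspherical manifold with zero simplicial volume has zero Euler characteristic. We prove this, in every dimension, for manifolds with a nonpositively curved cubulation. For the Davis manifolds of right-angled Coxeter groups we also determine exactly when the simplicial volume vanishes, and we show that all $L^2$-Betti numbers then vanish. The method reverses the localization argument of Gromov and Alpert–Katz.

## 1. Introduction

Let $\|M\|$ denote the simplicial volume of a closed oriented manifold [9].

**Question** (Gromov [10, p. 232]). If $M$ is aspherical and $\|M\|=0$, is $\chi(M)=0$?

A stronger conjecture predicts that all $L^2$-Betti numbers vanish [15, Conjecture 14.1].

### Previous results

The implication holds trivially when $\|M\|$ is known to be positive. This covers negatively curved manifolds, locally symmetric spaces of noncompact type, and aspherical manifolds with relatively hyperbolic fundamental group; see the survey [14]. Inequalities $|\chi(M)|\le C\|M\|$ are known for:

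- affine manifolds, by Sullivan [18] and Smillie;
- nonpositively curved Riemannian manifolds of dimension four, by Kim and Wan [12];
- convex projective manifolds, and more generally smooth manifolds with an immersed straightening, by Bucher, Francaviglia and Rago [2].

Nonpositively curved cubulations are a main source of aspherical manifolds outside these classes [7]. The basic examples are the Davis manifolds $M(K)$, one for each flag triangulation $K$ of $S^{n-1}$. Milizia [16] posed the problems of answering Gromov's question for them and of characterizing the $K$ with $\|M(K)\|>0$. He found the characterization for $n=3$. For $n=4$ he isolated a twelve-vertex sphere as an unresolved case. Lai and Wan [13], working in dimension four, recently proved positivity in that case.

### New results

A *nonpositively curved cubical manifold* is a closed connected oriented topological $n$-manifold $M$, $n\ge1$, with a finite cube complex structure whose vertex links $K_v$ are flag simplicial complexes. Counting corners of cubes gives the Gauss–Bonnet formula of Charney and Davis [3]:

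$$\chi(M)=\sum_v\kappa(K_v),\qquad \kappa(K)=\sum_{\sigma\in K}\left(-\tfrac12\right)^{|\sigma|}.$$

Here $|\sigma|$ is the number of vertices of $\sigma$, and the empty face is included.

**Theorem A.** *Every nonpositively curved cubical $n$-manifold satisfies*

$$\sum_v w(K_v)\,|\kappa(K_v)|\le C_n\|M\|,$$

*where $C_n$ depends only on $n$, and $w(K)>0$ depends only on $K$. In particular, if $\|M\|=0$, then $\kappa(K_v)=0$ at every vertex, and $\chi(M)=0$.*

*If $K$ is the boundary complex of a convex polytope, then $w(K)\ge1$. So $|\chi(M)|\le C_n\|M\|$ when all links are polytopal.*

No smoothness, hyperbolicity, specialness or residual finiteness is assumed.

For a complex $L$ with vertex set $S$, let $M(L)\subset[-1,1]^S$ be the union of the faces whose set of free coordinates belongs to $L$. For a flag sphere $K$ this is the Davis manifold. Define a larger complex on the same vertices by

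$$K^{\rm am}=\{T\subset S:\text{ each vertex of }T\text{ is non-adjacent to at most one other vertex of }T\}.$$

Its faces are the subsets that generate amenable subgroups of the right-angled Coxeter group of $K$.

**Theorem B.** *Let $K$ be a flag triangulation of $S^{n-1}$. Then*

$$\|M(K)\|=0\iff [K]=0\ \text{ in }\ \widetilde H_{n-1}(K^{\rm am};\mathbb R).$$

*In this case all $L^2$-Betti numbers of the universal cover of $M(K)$ vanish.*

Thus both of Milizia's problems are solved in all dimensions. For fixed $n$, positivity is decided by linear algebra in time polynomial in $|S|$. For example, if $K$ is a suspension, then $K^{\rm am}$ is a cone. If $K$ is a pentagon, then $K^{\rm am}$ is a Möbius band in which $[K]$ survives.

Gromov's question for arbitrary aspherical manifolds remains open. Theorem A needs a cubulation of the manifold itself, and we prove the $L^2$ statement only for Davis manifolds.

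### Method

Alpert and Katz [1], following Gromov [11], subdivide a cycle and partially colour its vertices. They cancel the inessential simplices by averaging over amenable groups. What remains lies near the zero-dimensional strata, so the number of these strata bounds the simplicial volume from above.

We localize in the opposite direction. Every simplex in the universal cover, however large, is essential at only boundedly many vertices of the cubulation (§3). Subdivision and a partial colouring turn a fundamental cycle into small cycles in enlargements of the vertex links (§4). We then show that the curvature $\kappa$ can still be read off in these enlargements (§5). Amenable averaging itself gives the vanishing half of Theorem B (§6).

Counting configurations of halfspaces to obtain bounded cocycles is in the spirit of the median class [4].

## 2. Conventions

Coefficients are real. Simplicial complexes are finite and contain the empty face.

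**Chains.** For a complex $L$, let $C_j(L)$ be the span of the monomials $s_1\cdots s_j$ with $\{s_1,\dots,s_j\}\in L$, inside the exterior algebra on the vertices. The boundary is the graded derivation with $\partial s=1$. Thus $H_j(C(L))=\widetilde H_{j-1}(L)$, cones are acyclic, and $C(L*L')=C(L)\otimes C(L')$.

For a cycle $c$, let $\|c\|_L$ be the least $\ell^1$-norm of a cycle homologous to $c$ in $C(L)$. It vanishes only if $c$ is a boundary.

**Flag complexes.** Let $K$ be flag with vertex set $S$, and let $K_T$ be the subcomplex induced on $T\subset S$. Write $T\perp T'$ if $T$ and $T'$ are disjoint and every vertex of $T$ is adjacent to every vertex of $T'$. The *factors* of $T$ are the connected components of the graph on $T$ that joins distinct non-adjacent vertices. A set with exactly one factor is *irreducible*. So $T\in K^{\rm am}$ exactly when all factors of $T$ have at most two elements.

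**Cube complexes.** Let $M$ be a nonpositively curved cubical $n$-manifold, with universal cover $X$ and fundamental group $\Gamma$. Then $X$ is a CAT(0) cube complex. We regard halfspaces as sets of vertices. Two halfspaces *cross* if all four intersections formed from them and their complements are nonempty.

A halfspace $h$ *faces* a vertex $v$ if $v\notin h$ and $h$ contains a neighbour of $v$. The halfspaces facing $v$ correspond to the vertices of $K_v$. We use these standard facts [6, 17].

- **(F1)** Two distinct halfspaces facing $v$ either cross or are disjoint. They cross exactly when they are adjacent in $K_v$.
- **(F2)** A cube or halfspace that does not contain $v$ lies in a halfspace facing $v$.
- **(F3)** A halfspace facing both $u$ and $w$ crosses every halfspace that separates $u$ from $w$.
- **(F4)** At most $n$ halfspaces cross pairwise.

The cellular chain complex of $X$, modulo the cubes not containing $v$, is $C(K_v)$. The orientation of $M$ therefore gives a nonzero cycle $[K_v]\in C_n(K_v)$.

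## 3. A simplex has boundedly many essential vertices

**Definition.** Let $(\sigma_0,\dots,\sigma_p)$ be a tuple of faces of a flag complex, with union $T$. Vertices $s,t$, possibly equal, are *partners* if every $\sigma_i$ contains $s$ or $t$. The tuple is *inessential* if there is a nonempty $B\subset T$ such that:

- **(a)** $B$ is a union of two faces;
- **(b)** $B\perp T\setminus B$;
- **(c)** every vertex of $B$ has a partner in $B$.

It is *strongly inessential* if $B$ can be chosen to satisfy also:

- **(d)** any two distinct non-adjacent vertices of $B$ are partners.

If the $\sigma_i$ have a common vertex $s$, the tuple is strongly inessential, with $B=\{s\}$.

For vertices $v,x$ of $X$, let $\sigma_v(x)$ be the set of halfspaces that face $v$ and contain $x$. By (F1) it is a face of $K_v$. The *local tuple* of $\mathbf x=(x_0,\dots,x_p)$ at $v$ is

$$\sigma_v(\mathbf x)=(\sigma_v(x_0),\dots,\sigma_v(x_p)).$$

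**Lemma 1.** *Let $\mathbf x$ be a $(p+1)$-tuple of vertices of $X$.*

1. *Its local tuple is inessential at all but at most $R(n,p)$ vertices of $X$.*
2. *If $M=M(K)$, its local tuple is strongly inessential at all but at most $R(K,p)$ vertices of $X$.*

*The bounds depend only on the indicated data.*

*Proof.* (1) Let $V$ be a set of vertices at which the local tuple has no common vertex. We show that if $|V|$ exceeds a bound depending only on $n$ and $p$, then the local tuple is inessential at some vertex of $V$.

First note:

$$\text{every halfspace that meets }V\text{ contains some }x_i.\tag{1}$$

Otherwise its complement contains every $x_i$ and misses some $v\in V$. By (F2), the local tuple at $v$ would then have a common vertex.

For $v\in V$, list the vertices occurring in the local tuple as $h_1(v),\dots,h_r(v)$, where $r\le n(p+1)$. By the pigeonhole principle we may assume that the following do not depend on $v$:

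- the number $r$;
- the sets $A_a=\{i:x_i\in h_a(v)\}$;
- which pairs $h_a(v),h_b(v)$ are adjacent.

We identify the local tuples at all $v\in V$ through these indices.

Each $A_a$ is a nonempty proper subset of $\{0,\dots,p\}$. Hence $h_a(v)$ and $h_a(v')$ intersect, and so do their complements. They are therefore equal, strictly nested, or crossing.

Order $V$ linearly. Colour each pair $v<v'$ by the set of indices $a$ for which $h_a(v)$ crosses $h_a(v')$. If $V$ is large enough, Ramsey's theorem gives $n+1$ vertices all of whose pairs have the same colour. By (F4) that colour is the empty set. Take two of these vertices, $u$ and $w$, and partition the indices into

$$Z=\{a:h_a(u)=h_a(w)\},\quad P=\{a:h_a(u)\supsetneq h_a(w)\},\quad Q=\{a:h_a(u)\subsetneq h_a(w)\}.$$

Suppose $a\in P$. The neighbour of $w$ in $h_a(w)$ lies in $h_a(u)$. The edge joining it to $w$ crosses only the hyperplane of $h_a(w)$, so $w\in h_a(u)$. If instead $a\notin P$, then $h_a(u)\subset h_a(w)$, so $w\notin h_a(u)$. Using symmetry,

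$$P=\{a:w\in h_a(u)\},\qquad Q=\{a:u\in h_a(w)\}.$$

We claim that $B=P\cup Q$ works. Some halfspace facing $u$ contains $w$. By (1) it is one of the $h_a(u)$, so $B$ is nonempty.

By (F1), $P$ is a face at $u$ and $Q$ is a face at $w$. This gives (a). By (F3) and (F1), $Z\perp P$ at $u$ and $Z\perp Q$ at $w$. This gives (b).

For (c), let $a\in P$. The complement of $h_a(u)$ contains $u$ and misses $w$. By (F2) and (1), it lies in some $h_b(w)$. Then $b\in Q$ and $A_a\cup A_b=\{0,\dots,p\}$, so $b$ is a partner of $a$. The case $a\in Q$ is symmetric.

(2) The edges and hyperplanes of $X$ are now labelled by $S$, and crossing hyperplanes have adjacent labels. In the pigeonhole step, require also that the label of $h_a(v)$ does not depend on $v$.

Let $a,b\in B$ be distinct and non-adjacent, say $a\in P$ and $b\in Q$. Put $h=h_a(u)$ and $k=h_b(w)$. Their labels are distinct and non-adjacent, so their hyperplanes are distinct and do not cross. We have $w\in h\setminus k$ and $u\in k\setminus h$, and the neighbour of $u$ in $h$ lies in $h\cap k$. Hence no vertex lies outside $h\cup k$. So $a$ and $b$ are partners, which is (d). ∎

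## 4. Localization

For a flag complex $K$ on $S$, let $\Pi(K)\subset[0,1]^S$ be the convex hull of the indicator vectors $\mathbf 1_\sigma$, $\sigma\in K$. Give it the supremum metric. The *span* of a tuple of faces is the convex hull of their indicator vectors. We will use two observations.

- If $s\ne t$ are non-adjacent, then $m_s+m_t\le1$ for all $m\in\Pi(K)$.
- If $s,t$ are partners for a tuple, then $m_s+m_t\ge1$ on its span.

Let $L$ be a complex containing $K$, and let $o$ be a new symbol meaning "uncoloured". A *$\delta$-colouring with values in $L$* is a function $\lambda:\Pi(K)\to\operatorname{Vert}(L)\cup\{o\}$ such that:

- **(C1)** for every set $F$ of diameter less than $\delta$, the set $\lambda(F)\setminus\{o\}$ is a face of $L$;
- **(C2)** if $\operatorname{supp}m\in K$, then $\lambda(m)\in\operatorname{supp}m\cup\{o\}$.

The colouring *absorbs* a tuple if it never takes the value $o$ on the span of that tuple.

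**Proposition 2.** *For each vertex $v$ of $M$, let $\lambda_v$ be a $\delta$-colouring of $\Pi(K_v)$ with values in $L_v$ that absorbs all tuples with a common vertex. Use the same colouring at every lift of $v$. Suppose that for every tuple of at most $n+2$ vertices of $X$, the local tuple is absorbed at all but at most $R$ vertices. Then*

$$\sum_v\big\|[K_v]\big\|_{L_v}\le R\,c(n,\delta)\,\|M\|.$$

*Proof.* **Local chain maps.** Choose $N$ with $\left(\frac{n+1}{n+2}\right)^N<\delta$. Given a tuple $(\sigma_0,\dots,\sigma_p)$ of faces of $K_v$ with $p\le n+1$, take the affine simplex with vertices $\mathbf 1_{\sigma_i}$. Apply the barycentric subdivision operator $N$ times. Each resulting simplex has diameter less than $\delta$.

Replace each such simplex $(m_0,\dots,m_p)$ by the exterior product $\lambda_v(m_0)\cdots\lambda_v(m_p)$. Write the resulting sum as $\alpha o+\beta$, where $\alpha$ and $\beta$ do not involve $o$. Set

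$$F_v(\sigma_0,\dots,\sigma_p)=\alpha.$$

By (C1), $\alpha\in C_p(L_v)$. Each step commutes with the boundary, so $F_v$ is a chain map in degrees at most $n+1$. It vanishes on absorbed tuples. In degree $n$ its norm is at most $c(n,\delta)=((n+1)!)^N$.

**Summing over vertices.** Let $E_p$ be the vector space with basis the $(p+1)$-tuples of vertices of $X$, with the usual boundary. Then $E_*$ is a free $\mathbb R\Gamma$-resolution of $\mathbb R$, so its coinvariants $E_\Gamma$ compute $H_*(M)$. Define

$$\Lambda_v(\mathbf x)=\sum_{\tilde v\text{ over }v}F_v(\sigma_{\tilde v}(\mathbf x)).$$

The sum is finite and $\Gamma$-invariant. It defines a chain map $E_\Gamma\to C(L_v)$ in degrees at most $n+1$. In degree $n$,

$$\sum_v|\Lambda_v(\mathbf x)|_1\le R\,c(n,\delta).\tag{2}$$

**The image of the fundamental class.** Choose an equivariant, augmentation-preserving chain map $j$ from the cellular chains of $X$ to $E_*$ that sends each cube to a combination of tuples of its own vertices. It exists by induction on dimension, since $\Gamma$ permutes the cubes freely.

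Fix a lift $\tilde v$ of $v$ and put $g=F_v\circ\sigma_{\tilde v}\circ j$. By (F2), $g$ vanishes on cubes not containing $\tilde v$. So it induces a chain map $C(K_v)\to C(L_v)$.

By (C2), this map sends each face to a multiple of itself. The multiple is $1$ for the empty face, because $\lambda_v(0)=o$. Since $g$ commutes with $\partial$, induction shows that every multiple is $1$. Hence $\Lambda_v$ sends the fundamental class of $M$ to the class of $[K_v]$.

**Conclusion.** Choose an equivariant function from $X$ to its vertex set and apply it to the vertices of singular simplices. This gives a map of free resolutions from singular chains to $E_*$ that does not increase norms. So the fundamental class in $E_\Gamma$ has seminorm at most $\|M\|$. Now apply (2). ∎

## 5. Proof of Theorem A

### 5.1. Enlarging a link

Let $K$ be flag. A *block* is an irreducible set of at least two vertices that is a union of two faces. Let $K^+\supset K$ be the flag complex obtained by adding a vertex $e_B$ for each block $B$, with these adjacencies:

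- $e_B$ is adjacent to $s\in S$ when $s\in B$ or $\{s\}\perp B$;
- $e_B$ is adjacent to $e_{B'}$ when $B\perp B'$.

For a singleton we write $e_{\{s\}}=s$.

**Lemma 3.** *There is a $\frac15$-colouring with values in $K^+$ that absorbs every inessential tuple.*

*Proof.* Define $\lambda(m)$ by the first rule that applies, making arbitrary choices.

1. If $m_s\ge\frac35$ for some $s$, put $\lambda(m)=s$.
2. If $\operatorname{supp}m$ has a factor $B$ that is a union of two faces, with $m\ge\frac25$ on $B$, put $\lambda(m)=e_B$.
3. Otherwise put $\lambda(m)=o$.

The factors of a face are singletons, so (C2) holds.

Since $K^+$ is flag, (C1) follows once we show that colours of points $m,m'$ at distance less than $\frac15$ are equal or adjacent.

- If they are $s,t$, both from rule 1, then $m_s+m_t>1$. So $s$ and $t$ are equal or adjacent.
- If $\lambda(m)=e_B$ comes from rule 2 and $\lambda(m')=s$ from rule 1, then $s\in\operatorname{supp}m$. So $s\in B$ or $\{s\}\perp B$.
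- If they are $e_B,e_{B'}$, both from rule 2, then $B'$ is an irreducible subset of $\operatorname{supp}m$. So $B'\subset B$ or $B'\perp B$. By symmetry, $B=B'$ or $B\perp B'$.

Finally let $m$ lie in the span of an inessential tuple, with $B$ and $T$ as in the definition. If rule 1 does not apply, then (c) gives $m>\frac25$ on $B$. Thus $B\subset\operatorname{supp}m\subset T$. By (a) and (b), rule 2 applies to any factor of $B$. ∎

Lemma 1(1), Proposition 2 and Lemma 3 give

$$\sum_v\big\|[K_v]\big\|_{K_v^+}\le C_n'\,\|M\|,\tag{3}$$

with $C'_n$ depending only on $n$. It remains to bound the left side from below.

### 5.2. Curvature and the deleted join

The *deleted join* $D(K)$ has two vertices $s',s''$ for each $s\in S$. Its faces are the sets $\sigma'\cup\tau''$ with $\sigma,\tau\in K$ disjoint. Define chain maps $\iota,z:C(K)\to C(D(K))$ as the restrictions of the algebra homomorphisms given by

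$$\iota(s)=s',\qquad z(s)=\tfrac12(s'+s'').$$

**Lemma 4.** *For every cycle $c\in C(K)$, the cycle $z(c)$ is homologous to $\kappa(K)\,\iota(c)$. If $\iota(c)$ is not a boundary, then every face of $K$ is contained in a face that occurs in $c$.*

*Proof.* Put $d_s=s''-s'$, which is a cycle. For an oriented face $\sigma=s_1\cdots s_k$, put $d_\sigma=d_{s_1}\cdots d_{s_k}$. Write

$$c=\sigma\,c_\sigma+(\text{monomials not containing all of }\sigma),$$

where $c_\sigma\in C(\operatorname{Lk}\sigma)$. Then $c_\sigma$ is a cycle. Expanding $z(s)=s'+\frac12d_s$ gives

$$z(c)=\sum_{\sigma\in K}2^{-|\sigma|}\,d_\sigma\,\iota(c_\sigma).\tag{4}$$

Let $a$ be a cycle in any complex $L$, and let $s$ be a vertex of $L$. The cycle $\iota(a)+d_s\,\iota(a_s)$ is obtained from $\iota(a)$ by replacing $s'$ with $s''$. It lies in the cone $s''*(L\setminus s)'\subset D(L)$, so it is a boundary.

Apply this with $L=\operatorname{Lk}\sigma$ and $a=c_\sigma$, and multiply by the cycle $d_\sigma$. Since $D(\sigma)*D(\operatorname{Lk}\sigma)\subset D(K)$, the sum

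$$d_\sigma\,\iota(c_\sigma)+d_{\sigma s}\,\iota(c_{\sigma s})$$

is a boundary in $D(K)$. By induction,

$$d_\sigma\,\iota(c_\sigma)\ \text{ is homologous to }\ (-1)^{|\sigma|}\iota(c)\quad\text{for every }\sigma\in K.\tag{5}$$

Substituting in (4) proves the first assertion. If $\iota(c)$ is not a boundary, then (5) forces $c_\sigma\ne0$ for every $\sigma$. This is the second assertion. ∎

**Lemma 5.** *If $K$ is flag and its vertex set is a nonempty union of two faces $P,Q$, then $z$ induces zero on homology.*

*Proof.* Let $c$ be a cycle of degree $d$. By Lemma 4 we may assume that $\iota(c)$ is not a boundary, and it suffices to prove $\kappa(K)=0$. Then $d\ge1$, all maximal faces have $d$ vertices, and all of them occur in $c$.

Let $\sigma$ be a maximal face and $s\in\sigma$. Since $c$ is a cycle, $\sigma\setminus\{s\}$ lies in a second maximal face, with new vertex $\bar s\notin\sigma$. By flagness, $s$ is the unique vertex of $\sigma$ not adjacent to $\bar s$. The vertices $\bar s$ are therefore distinct, so $K$ has at least $2d$ vertices.

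It follows that $P$ and $Q$ are disjoint maximal faces. Taking $\sigma=P$ gives $Q=\{\bar s:s\in P\}$, and the only non-adjacent pairs are the pairs $\{s,\bar s\}$. So $K$ is a join of $d$ copies of $S^0$, and $\kappa(K)=(1-2\cdot\frac12)^d=0$. ∎

**Lemma 6.** *Let $K$ be flag, with at most $n$ vertices in each face. Then $z$ extends to a chain map $z^+:C(K^+)\to C(D(K))$ whose norm in degree $n$ is at most a constant $C_n''$ depending only on $n$.*

*Proof.* Let $B$ be a block. Since we work over a field, Lemma 5 gives a map $H_B:C_*(K_B)\to C_{*+1}(D(K_B))$ with $\partial H_B+H_B\partial=z$. The formulas

$$z_B(\sigma)=z(\sigma),\qquad z_B(e_B\sigma)=H_B(\sigma)$$

define a chain map $z_B:C(e_B*K_B)\to C(D(K_B))$.

A block has at most $2n$ vertices, so the complexes $K_B$ have finitely many isomorphism types. Transport one fixed choice for each type. Then the norms of the $H_B$ are bounded in terms of $n$.

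Up to order and sign, each face of $K^+$ is uniquely a product

$$(e_{B_1}\sigma_1)\cdots(e_{B_k}\sigma_k)\,\sigma_0.$$

Here the $\sigma_i$ are faces of $K$. For $i\ge1$ we have $\sigma_i\subset B_i$ and $\sigma_0\perp B_i$, and $B_i\perp B_j$ for $i\ne j$. Let $z^+$ send this face to

$$H_{B_1}(\sigma_1)\cdots H_{B_k}(\sigma_k)\,z(\sigma_0).$$

Each factor keeps its degree, so the definition does not depend on the order of the blocks. The image lies in $D(K_{B_1})*\cdots*D(K_{B_k})*D(\sigma_0)\subset D(K)$.

Since $z$ is multiplicative, $z^+$ agrees with $z_{B_1}\otimes\cdots\otimes z_{B_k}\otimes z$ on the whole subcomplex

$$(e_{B_1}*K_{B_1})*\cdots*(e_{B_k}*K_{B_k})*\sigma_0.$$

Hence $z^+$ is a chain map. In degree $n$ we have $k\le n$, which gives the norm bound. ∎

### 5.3. Conclusion

For a vertex link $K$ of $M$, define

$$w(K)=\big\|\iota[K]\big\|_{D(K)}.$$

By Lemmas 4 and 6,

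$$w(K)\,|\kappa(K)|=\big\|z[K]\big\|_{D(K)}\le C_n''\,\big\|[K]\big\|_{K^+}.$$

Together with (3), this is the inequality of Theorem A. It remains to prove the two claims about $w(K)$.

**Positivity.** The open cone $O=\{y\in\mathbb R_{\ge0}^S:\operatorname{supp}y\in K\}$ is homeomorphic to an open neighbourhood of the vertex in $M$. So $O$ is a contractible manifold.

Let $\operatorname{Conf}(O)=\{(a,b)\in O\times O:a\ne b\}$. The projection $(a,b)\mapsto b$ is a fibre bundle [8]. Its base is contractible, so the inclusion of the fibre $(O\setminus0)\times\{0\}\simeq K$ is an isomorphism on homology.

The formula $\sum a_ss'+\sum b_ss''\mapsto(a,b)$ maps $D(K)$ into $\operatorname{Conf}(O)$, because $a$ and $b$ have disjoint supports and are not both zero. It sends $\iota[K]$ to the class $[K]$ of the fibre. That class is nonzero, since $[K]$ is a nonzero top-dimensional cycle. Hence $\iota[K]$ is not a boundary, and $w(K)>0$.

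**Polytopal links.** Realize $K$ as the boundary of a convex polytope in $\mathbb R^n$, with vertices $u_s$ and with $0$ in its interior. Extend $s'\mapsto u_s$ and $s''\mapsto-u_s$ linearly over $D(K)$. The image misses $0$, because the cones over disjoint faces meet only at $0$.

As in Sullivan's argument [18], signed intersection with a generic ray from $0$ defines a cocycle on $D(K)$. It takes values in $\{0,\pm1\}$ on faces, and the value $\pm1$ on $\iota[K]$. Hence $w(K)\ge1$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Put $M=M(K)$. All its vertex links are $K$. Let $W$ be the group generated by involutions $s\in S$, with adjacent generators commuting, and let $W_T$ be the subgroup generated by $T\subset S$.

We use the standard description of $X$ [7]. Its vertices are the elements of $W$, and its cubes are the cosets $gW_\sigma$ with $\sigma\in K$. The group $\Gamma$ is the kernel of $W\to(\mathbb Z/2)^S$. The orientation character $\operatorname{sgn}:W\to\{\pm1\}$ sends every generator to $-1$.

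### 6.1. If $[K]$ survives in $K^{\rm am}$, then $\|M\|>0$

Fix distinct positive numbers $\rho_s$, $s\in S$. For $m\in\Pi(K)$ put

$$y_s=\rho_sm_s,\qquad r_s(m)=y_s-\max_{J}\,\min_{t\in J}y_t.$$

Here $J$ runs over the irreducible three-element sets containing $s$, and an empty maximum is $0$. The functions $r_s$ are continuous, and $0\le r_s\le y_s$.

In any irreducible triple, a vertex with least $y$-value has $r_s=0$. So $\{s:r_s(m)>0\}$ contains no irreducible triple. It is therefore a face of $K^{\rm am}$.

We claim that some $r_s(m)$ is positive whenever $m$ lies in the span of a strongly inessential tuple. Take $B$ and $T$ as in the definition. By (c), $m$ is positive somewhere on $B$. Let $B_0$ be a factor of $B$ on which $m$ is not identically zero. By (b), it is also a factor of $T$.

By (d), $m_s+m_t=1$ for distinct non-adjacent $s,t\in B_0$. Since $B_0$ is irreducible, $m$ takes at most two values on it. The $\rho_s$ are distinct, so the positive maximum of $y$ on $B_0$ is attained at most twice.

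Let $s$ attain this maximum. An irreducible triple containing $s$ either lies in $B_0$ or has a vertex outside $T$, where $y=0$. In both cases the minimum of $y$ on the triple is less than $y_s$. So $r_s(m)>0$, as claimed.

There are only finitely many spans, and each is compact. So for some $\varepsilon>0$ we have $\max_sr_s\ge\varepsilon$ on the spans of all strongly inessential tuples. Let $\lambda(m)$ be any $s$ with $r_s(m)\ge\varepsilon$, or $o$ if there is none.

Choose $\delta$ so that each $r_s$ varies by less than $\varepsilon$ on sets of diameter less than $\delta$. All colours $s$ occurring on such a set satisfy $r_s>0$ throughout it, which gives (C1). Condition (C2) follows from $r_s\le y_s$. Thus $\lambda$ is a $\delta$-colouring with values in $K^{\rm am}$ that absorbs every strongly inessential tuple. Lemma 1(2) and Proposition 2 give

$$\big\|[K]\big\|_{K^{\rm am}}\le C(K)\,\|M\|.$$

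### 6.2. If $\|M\|>0$, then $[K]$ survives in $K^{\rm am}$

This is amenable reduction [1, 11] in dual form.

Coning along geodesics gives an equivariant chain map from $E_*$ to the singular chains of $X$ that does not increase norms. So the fundamental class has positive seminorm in $E_\Gamma$. By Hahn–Banach there is a bounded $\Gamma$-invariant cocycle $f:W^{n+1}\to\mathbb R$ with $\langle f,[M]\rangle\ne0$. Averaging over $W/\Gamma$ with signs preserves this pairing, so we may assume that

$$f(gx_0,\dots,gx_n)=\operatorname{sgn}(g)\,f(x_0,\dots,x_n)\qquad(g\in W).$$

For $T\in K^{\rm am}$, the group $W_T$ is a product of groups of order two and infinite dihedral groups. It therefore has a left-invariant mean $\mu_T$. For a chain $T_0\subsetneq\dots\subsetneq T_n$ of faces of $K^{\rm am}$, define the iterated mean

$$\bar f(T_0,\dots,T_n)=\int\!\cdots\!\int f(x_0,\dots,x_n)\,d\mu_{T_n}(x_n)\cdots d\mu_{T_0}(x_0).$$

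Integrating the cocycle identity shows that $\bar f$ is a cocycle. If $T_0$ contains a vertex $s$, then all the means are $s$-invariant while $f$ changes sign under $s$. So $\bar f(T_0,\dots,T_n)=0$ in that case. Consequently

$$\eta(T_1,\dots,T_n)=\bar f(\varnothing,T_1,\dots,T_n)$$

is a cocycle on the barycentric subdivision of $K^{\rm am}$.

For $\sigma\in K$, the mean $\mu_\sigma$ is the uniform measure on the finite group $W_\sigma$. Replacing the barycentre of each cube by the average of its vertices defines a $W$-equivariant, augmentation-preserving chain map from the barycentric subdivision of $X$ to $E_*$. The fundamental cycle of $M$ is the signed sum of $2^{|S|}$ translates of the cone on the subdivided cycle $[K]$. Therefore

$$\langle f,[M]\rangle=\pm2^{|S|}\langle\eta,[K]\rangle.$$

So $[K]$ is not a boundary in $K^{\rm am}$.

### 6.3. If $[K]$ bounds in $K^{\rm am}$, the $L^2$-Betti numbers vanish

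The argument uses the $L^2$-acyclicity of infinite abelian groups, in the spirit of Cheeger and Gromov [5].

Put $Y=M(K^{\rm am})\supset M$. We first show that $[M]$ bounds in $Y$. Let $I$ be the oriented $1$-cell of $[-1,1]$. Send a face $T\in K^{\rm am}$ to the product chain with factor $I$ in the coordinates of $T$ and factor $\partial I$ in the others. This is an injective chain map from $C(K^{\rm am})$ to the cellular chains of $Y$. It sends $[K]$ to a nonzero $n$-cycle of $M$. Hence $[M]$ bounds in $Y$.

Let $\mathcal U$ be the algebra of operators affiliated to the von Neumann algebra of $\Gamma$. Let $C(X)$ be the cellular chain complex, and put

$$\mathsf P=\mathcal U\otimes_{\mathbb R\Gamma}C(X),\qquad \overline{\mathsf P}=C(X)\otimes_{\mathbb R\Gamma}\mathcal U.$$

In the second formula $\Gamma$ acts on the right through inverses. We use two facts from [15, Chapter 8]:

- the $k$th $L^2$-Betti number is $\dim_{\mathcal U}H_k(\mathsf P)$;
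- if $g\in\Gamma$ has infinite order, then $g-1$ is invertible in $\mathcal U$, because it is injective with dense image on $\ell^2\Gamma$.

Choose an equivariant diagonal approximation on $X$ that carries each cube $q$ into $C(q)\otimes C(q)$. It induces a chain map on cellular chains

$$\Delta:C(M)\to\overline{\mathsf P}\otimes_{\mathcal U}\mathsf P.$$

We extend $\Delta$ over $Y$. For a cube $q$ of $Y$, let $\mathsf P_q\subset\mathsf P$ and $\overline{\mathsf P}_q\subset\overline{\mathsf P}$ be the subcomplexes generated by the cells lying over $q\cap M$. They increase with $q$. For $q\subset M$ we have $\Delta(q)\in\overline{\mathsf P}_q\otimes_{\mathcal U}\mathsf P_q$.

Suppose $q\not\subset M$. The set of free coordinates of $q$ then has $k\ge1$ factors of size two, and its other factors are singletons. So $q\cap M$ is the product of a $k$-torus and a cube. Coordinate projection retracts $M$ onto it, so its fundamental group $\mathbb Z^k$ injects into $\Gamma$.

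A finite free resolution of $\mathbb R$ over $\mathbb R[\mathbb Z^k]$ becomes contractible after inverting $g-1$ for a generator $g$. Hence $\mathsf P_q$ is contractible, and $\overline{\mathsf P}_q\otimes_{\mathcal U}\mathsf P_q$ is acyclic. By induction on dimension we can therefore choose $\Delta(q)$ in this complex with $\partial\Delta(q)=\Delta(\partial q)$.

Since $[M]$ bounds in $Y$, the cycle $\Delta[M]$ is a boundary. All modules involved are finitely generated and free. So $n$-cycles of $\overline{\mathsf P}\otimes_{\mathcal U}\mathsf P$ correspond to chain maps

$$\operatorname{Hom}_{\mathcal U}(\overline{\mathsf P}_{n-*},\mathcal U)\to\mathsf P_*,$$

and boundaries correspond to null-homotopic maps. The map given by $\Delta[M]$ is cap product with $[M]$. By Poincaré duality it is a chain homotopy equivalence over $\mathbb R\Gamma$, and hence over $\mathcal U$.

This equivalence is null-homotopic, so $\mathsf P$ is acyclic. All $L^2$-Betti numbers therefore vanish. This proves Theorem B. ∎
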